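\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{On restricted families of projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Marstrand theorem for smooth families of linear projections with any number of parameters. The derivatives of the kernels of a family define a quiver representation. We bound the Hausdorff dimension of almost every projection of a set from below in terms of its subrepresentations, and show that no better bound in terms of this representation is possible. Together with Kronecker's classification, this determines the optimal projection theorem for every pencil of linear maps. Special cases are the restricted projection theorem for hyperplanes and the dimension bounds of Zahl and Gan for unions of lines and planes. The proof uses entropy and no Fourier analysis.
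\end{abstract}

\maketitle

\section{Introduction}

The projection theorem of Marstrand \cite{Mar} and Mattila \cite{Mat75} states that a Borel set $A\subset\R^n$ satisfies
\begin{equation}\label{eq marstrand}
\dim \pi(A)=\min(\dim A,m)
\end{equation}
for almost every orthogonal projection $\pi$ of rank $m$. Here $\dim$ denotes Hausdorff dimension.

The restricted projection problem asks what remains of \eqref{eq marstrand} when $\pi$ ranges over a given smaller family. F\"assler and Orponen \cite{FO} conjectured that it survives for suitably curved one parameter families in $\R^3$. This was proved in \cite{KOV,PYZ,six}, and extended to $\R^n$ by Gan, Guo and Wang \cite{GGW}. For many families \eqref{eq marstrand} is false, because some subspace is compressed by all their members, and one then asks for the best lower bound. For the maps $(x,y)\mapsto x+ty$ from $\R^{2m}$ to $\R^m$, this is essentially Oberlin's conjecture on unions of lines \cite{Ob}, which was settled by Zahl \cite{Zahl}.

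We answer this question for all pencils $\pi^{(0)}+t\pi^{(1)}$ of linear maps, in Theorem \ref{thm pencil}. We follow an idea of Becker, Durcik and Lin \cite{BDL}. They regard the linear maps in a singular Brascamp-Lieb form as a quiver representation, and use the list of indecomposable representations to sort out all degenerate cases at once. In Sections \ref{subsec families} and \ref{subsec symbol} we attach a quiver representation to a family of projections. Our main result, Theorem \ref{thm main}, is a lower bound in terms of this representation, valid for curved families and any number of parameters. Theorem \ref{thm sharp} shows that it is optimal. In Section \ref{subsec class} we evaluate the bound for one parameter, where a classification is available. Sections \ref{subsec planes} and \ref{subsec lit} contain an application and a comparison with known cases.

\subsection{Families of projections}\label{subsec families}

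\begin{definition}
A \emph{family} is a smooth map $t\mapsto\pi_t$ from an open set $U\subset\R^p$ to the linear maps $\R^n\to\R^m$. Put $K_t=\ker\pi_t$. The family is \emph{regular} if $r=\dim K_t$ is constant and, for each $g\ge0$, the space
\[
F_t^g=\operatorname{span}\{\partial^\kappa v(t) : |\kappa|\le g,\ v \text{ a smooth local section of } K\}
\]
has dimension independent of $t$. We set $F_t^{-1}=0$.
\end{definition}

A real analytic family becomes regular after removing a closed null set from $U$, if $U$ is connected. For a regular family, the derivative $\partial_a$ maps sections of $F^g$ to sections of $F^{g+1}$. By the Leibniz rule it induces linear maps
\begin{equation}\label{eq B}
B_a(t): F_t^g/F_t^{g-1}\to F_t^{g+1}/F_t^{g}\,,\qquad a=1,\dots,p\,,
\end{equation}
and these commute.

\subsection{The symbol}\label{subsec symbol}

\begin{definition}
A \emph{module} is a finite dimensional graded real vector space $\M=M_0\oplus M_1\oplus\cdots$ together with commuting linear maps $B_1,\dots,B_p$ that raise the degree by one. The \emph{symbol} $\M_t$ of a regular family is the module $\bigoplus_g F_t^g/F_t^{g-1}$ with the maps \eqref{eq B}.
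\end{definition}

Thus a module is a representation of the quiver with vertices $0,1,2,\dots$ and $p$ arrows from each vertex to the next. A subspace $W\subset M_0$ generates the submodule $\bigoplus_g W_g$, where $W_g$ is spanned by the $B^\kappa W$ with $|\kappa|=g$. For $0\le d\le \dim M_0$ put
\[
\beta_d(\M)=\min_{W\subset M_0,\ \dim W=d}\ \sum_{g\ge1}\dim W_g\,.
\]

\begin{definition}
For a regular family put $\beta_d=\min_{t\in U}\beta_d(\M_t)$ for $0\le d\le r$, and $\beta_{r+1}=\infty$. The \emph{profile} of the family is
\[
\phi(s)=\max_{0\le j\le r}\min(s-j,\beta_{j+1})\,,\qquad 0\le s\le n\,.
\]
\end{definition}

The sequence $\beta_d$ is nondecreasing and $\beta_0=0$. It follows that
\begin{equation}\label{eq stair}
\phi(s)=\min(s-j,\beta_{j+1})\quad\text{for the largest $j$ with } j+\beta_j\le s\,.
\end{equation}
So $\phi$ is a continuous staircase with slopes $0$ and $1$.

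\subsection{The projection theorem}

\begin{theorem}\label{thm main}
Let $(\pi_t)_{t\in U}$ be a regular family with profile $\phi$, and let $A\subset\R^n$ be a Borel set. Then
\[
\dim\pi_t(A)\ge\phi(\dim A)\qquad\text{for almost every } t\in U\,.
\]
More precisely, there is $c_0>0$, depending only on $n$ and $p$, such that for all $0\le\alpha<\phi(\dim A)$
\begin{equation}\label{eq exceptional}
\dim\{t\in U:\dim\pi_t(A)<\alpha\}\le p-c_0(\phi(\dim A)-\alpha)\,.
\end{equation}
\end{theorem}

Every module $\M$ defines a family on its underlying space, namely
\[
\pi_t=\Pi\exp(-t\cdot B)\,,\qquad t\in\R^p\,,
\]
where $\Pi$ is the projection onto $\bigoplus_{g\ge1}M_g$ along $M_0$. We call such families \emph{flat}.

\begin{theorem}\label{thm sharp}
The flat family of $\M$ is regular, and its symbol at each point is isomorphic to the submodule generated by $M_0$. For every $0\le s\le\dim\M$ there is a compact set $A$ with $\dim A=s$ and $\dim\pi_t(A)\le\phi(s)$ for all $t$.
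\end{theorem}

Symbols are generated in degree zero. So every symbol belongs to a family for which Theorem \ref{thm main} is sharp at all dimensions.

\subsection{Classification for one parameter}\label{subsec class}

Let $p=1$. For $k\ge0$ let $\mathbf I_k$ be the module $\R\to\cdots\to\R$ with identity maps, supported in degrees $0,\dots,k$.

\begin{theorem}\label{thm one}
For a regular one parameter family there are unique integers $0\le k_1\le\dots\le k_r$ such that $\M_t\cong\mathbf I_{k_1}\oplus\dots\oplus\mathbf I_{k_r}$ for all $t$. They satisfy
\begin{equation}\label{eq beta}
\beta_d=k_1+\dots+k_d\,,\qquad 0\le d\le r\,.
\end{equation}
\end{theorem}

A \emph{pencil} is a family $\pi_t=\pi^{(0)}+t\pi^{(1)}$, $t\in\R$. It is a representation of the Kronecker quiver, so it is a direct sum of the blocks listed in Appendix \ref{sec list}. Only the blocks $\mathbf L_k:\R^{k+1}\to\R^k$ affect the answer.

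\begin{theorem}\label{thm pencil}
Let $\pi_t:\R^n\to\R^m$ be any pencil, and let $\mathbf L_{k_1},\dots,\mathbf L_{k_r}$, with $k_1\le\dots\le k_r$, be its summands of type $\mathbf L$. Define $\phi$ using \eqref{eq beta}. Then for each $0\le s\le n$ the following hold.
\begin{enumerate}
\item[i)] Every Borel set $A$ of dimension $s$ satisfies $\dim\pi_t(A)\ge\phi(s)$ for almost every $t$.
\item[ii)] Some compact set $A$ of dimension $s$ satisfies $\dim\pi_t(A)\le\phi(s)$ for every $t$.
\end{enumerate}
\end{theorem}

For example, for $\mathbf L_2^{\oplus3}:\R^9\to\R^6$ the optimal bound is the piecewise linear function through $(0,0)$, $(2,2)$, $(3,2)$, $(5,4)$, $(6,4)$, $(8,6)$, $(9,6)$.

\subsection{Unions of planes}\label{subsec planes}

For several parameters the classification of modules is wild in general, but the numbers $\beta_d$ can often be computed directly.

\begin{corollary}\label{cor planes}
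Let $\mathcal L$ be a linear space of real $m\times p$ matrices, of dimension $r$. Define $\phi$ using
\[
\beta_d=\min_{W\subset\mathcal L,\ \dim W=d}\ \dim\sum_{L\in W}L(\R^p)\,.
\]
If $A\subset\mathcal L\times\R^m$ is a Borel set of dimension $s$, then the union of the planes $\{(t,b+Lt):t\in\R^p\}$ with $(L,b)\in A$ has dimension at least $p+\phi(s)$. This is sharp for every $\mathcal L$ and $s$.
\end{corollary}

If $\mathcal L$ consists of all matrices, then $\beta_d=\lceil d/p\rceil$. If $\mathcal L$ consists of the symmetric $p\times p$ matrices, the planes are Lagrangian and $\beta_d$ is the least $a$ with $a(a+1)/2\ge d$. Hence a family of Lagrangian planes of dimension $a(a+3)/2+\sigma$, with $0\le a<p$ and $0\le\sigma\le a+2$, covers a set of dimension at least $p+a+\min(\sigma,1)$.

\subsection{Known cases in the literature}\label{subsec lit}

\subsubsection{Full families and first order conditions}
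For a chart of the whole Grassmannian we have $\beta_1=m$, and Theorem \ref{thm main} reduces to \eqref{eq marstrand}. J\"arvenp\"a\"a, J\"arvenp\"a\"a and Keleti \cite{JJK} proved staircase shaped bounds which are optimal if one knows only that the family is immersed in the Grassmannian. Their hypothesis involves only first derivatives.

\subsubsection{One block}
The case $p=r=1$, $k_1=n-1$ is the restricted projection theorem for hyperplanes. It was proved with decoupling, in \cite{six} for $n=3$ and in \cite{GGW} for all $n$.

\subsubsection{Blocks of size one}
The pencil $\mathbf L_1^{\oplus r}$ corresponds to Zahl's theorem \cite{Zahl}. Corollary \ref{cor planes} for the space of all matrices is Gan's theorem on unions of planes \cite{Gan}. Both rest on multilinear Kakeya type inequalities.

To our knowledge, the optimal bound was not known for general pencils or for general spaces $\mathcal L$, and the bound for curved families with several blocks is new.

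\subsubsection{Further questions}
A family that is not flat can be better than its symbol. For the projections onto a curved family of lines in $\R^3$ we have $(k_1,k_2)=(0,1)$, while \eqref{eq marstrand} holds by \cite{KOV,PYZ}. In particular we do not recover the cases of \cite{GGW} with rank below $n-1$. It would be interesting to have a bound that also sees the orders to which vectors of $K_t$ remain in the kernel.

\subsection{Comparison of methods}

We use the broad and narrow dichotomy of Bourgain and Guth \cite{BG} in the way Zahl does in \cite{Zahl}. The main new step is the estimate for the broad case, Proposition \ref{prop broad}. Multilinear Kakeya inequalities only detect $W_1$, whereas we need the whole submodule generated by $W$.

To detect it, we freeze directions as in Guth's proof of the multilinear Kakeya inequality \cite{Guth}. We then add up local entropies as Hochman and Shmerkin do \cite{HS}, but over anisotropic boxes of the kind used by Tao and Wright \cite{TW}. Within one box we use an entropy version of Christ's method of refinements \cite{Christ}. Katz, Wu and Zahl \cite{KWZ} used anisotropic induction on scales for a related problem in $\R^3$. The decomposition in Theorem \ref{thm one} is classical: the $k_i$ are Brunovsk\'y's controllability indices \cite{Bru}, up to a shift by one. For symbols of curves of flags see \cite{DZ}.

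\section{The classification: Proof of Theorem \ref{thm one}}

\begin{proof}[Proof of Theorem \ref{thm one}]
Fix $t$ and write $B=B_1(t)$. By the definition of $F^g_t$, the maps $B:M_g\to M_{g+1}$ are surjective. Choose a basis $e_1,\dots,e_r$ of $M_0$ adapted to the increasing flag of subspaces $M_0\cap\ker B^g$. Let $k_i$ be the largest $g$ with $B^ge_i\ne0$, and order the basis so that $k_i$ is nondecreasing. Then the vectors $B^ge_i$ with $k_i\ge g$ form a basis of $M_g$. This gives the decomposition. Since $\dim M_g=\#\{i:k_i\ge g\}$, the $k_i$ are unique and independent of $t$.

If $W\subset M_0$ has dimension $d$, then
\[
\dim B^gW\ge\max(0,\,d-\#\{i:k_i<g\})=\#\{i\le d:k_i\ge g\}\,,
\]
with equality for $W=\operatorname{span}(e_1,\dots,e_d)$. Summing over $g\ge1$ gives \eqref{eq beta}.
\end{proof}

\section{Sharpness: Proof of Theorems \ref{thm sharp} and \ref{thm pencil}}

The examples come from subspaces. In this section we take Theorem \ref{thm main} for granted.

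\begin{lemma}\label{lem examples}
Suppose that for each $0\le d\le r$ there is a subspace $\Sigma_d\subset\R^n$ with $\dim\Sigma_d=d+\beta_d$ and $\dim\pi_t\Sigma_d\le\beta_d$ for all $t$. Then for each $0\le s\le n$ there is a compact set $A$ with $\dim A=s$ and $\dim\pi_t(A)\le\phi(s)$ for all $t$.
\end{lemma}

\begin{proof}
Let $j$ be as in \eqref{eq stair}. Suppose first that $\phi(s)=s-j$. Let $A'$ be a compact set of dimension $s-j-\beta_j$ in a complement of $\Sigma_j$, and let $A$ be the sum of $A'$ and the unit ball of $\Sigma_j$. We have $\dim(\R^a\times A')=a+\dim A'$ for all $a$, and the same with a ball in place of $\R^a$. So $\dim A=s$. The set $\pi_t(A)$ lies in a linear image of $\pi_t\Sigma_j\times A'$, hence has dimension at most $s-j$.

Otherwise $\phi(s)=\beta_{j+1}$ and $s<\dim\Sigma_{j+1}$. Then any compact $A\subset\Sigma_{j+1}$ of dimension $s$ will do.
\end{proof}

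\begin{proof}[Proof of Theorem \ref{thm sharp}]
Let $\M'$ be the submodule generated by $M_0$. We have $K_t=e^{t\cdot B}M_0$ and $\partial^\kappa e^{t\cdot B}v=e^{t\cdot B}B^\kappa v$. Hence $F^g_t=e^{t\cdot B}(M'_0\oplus\dots\oplus M_g')$, and $e^{t\cdot B}$ induces an isomorphism $\M'\cong\M_t$. Let $W$ attain the minimum defining $\beta_d(\M)$, and put $\Sigma_d=\bigoplus_gW_g$. This space is invariant under $e^{-t\cdot B}$, so $\pi_t\Sigma_d=\bigoplus_{g\ge1}W_g$ for all $t$. Now apply Lemma \ref{lem examples}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm pencil}]
Constant changes of bases do not affect the claims, so we may assume that the pencil is a direct sum of blocks from Table \ref{table}. Outside a finite set of $t$, the blocks not of type $\mathbf L$ are injective. The kernel of $\mathbf L_k$ is spanned by $(1,t,\dots,t^k)$. This vector and its first $k$ derivatives form a basis of $\R^{k+1}$, so the symbol of $\mathbf L_k$ is $\mathbf I_k$. Thus the pencil is regular outside a finite set, and i) follows from Theorems \ref{thm main} and \ref{thm one}. For ii) apply Lemma \ref{lem examples}, with $\Sigma_d$ the domain of $\mathbf L_{k_1}\oplus\dots\oplus\mathbf L_{k_d}$.
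\end{proof}

\begin{proof}[Proof of Corollary \ref{cor planes}]
The family $\pi_t(L,b)=b+Lt$ is flat, with $M_0=\mathcal L$, $M_1=\R^m$ and $B_aL=-Le_a$. The slice of the union at $t$ is $\pi_t(A)$. So the lower bound follows from Theorem \ref{thm main} and the slicing inequality \cite[Theorem 7.7]{Mat95}.

The sets in Lemma \ref{lem examples} lie in some $\Sigma_d+A'$ with $\beta_d+\dim A'=\phi(s)$, where possibly $A'=\{0\}$. Since $\pi_t\Sigma_d=\pi_0\Sigma_d$, the corresponding union lies in the image of $\R^p\times\pi_0\Sigma_d\times A'$ under the smooth map $(t,z,x)\mapsto(t,z+\pi_tx)$. So its dimension is at most $p+\phi(s)$.
\end{proof}

\section{Proof of Theorem \ref{thm main}}

We may assume $r\ge1$. Covering $U$ by countably many small cubes and rescaling, we may also assume that $t$ ranges over $[0,1]^p$ and that all bundles $F^g$ have smooth frames there. Constants $C,c>0$ may depend on the family and on the measure $\mu$ below. Constants $C_0$ depend only on $n$ and $p$. All of them may change from line to line.

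\subsection{Coordinates}
The flag $F^g$ increases strictly until it stabilizes, so $F^n=F^{n-1}$. Split the coordinates of $\R^n$ into groups, $\R^n=V_0\oplus\dots\oplus V_n$, some of which may be empty. We can do this so that there are invertible matrices $G(t)$, smooth in $t$, with
\[
G(t)F^g_t=V_0\oplus\dots\oplus V_g\,,\qquad 0\le g<n\,.
\]
We identify $V_g$ with $F_t^g/F_t^{g-1}$ for $g<n$, and extend $B_a(t)$ by zero to $V_n$. Differentiating the sections $G^{-1}e$, $e\in V_g$, gives
\begin{equation}\label{eq ode}
(\partial_aG)G^{-1}=-B_a+R_a\,,\qquad R_a(t)V_g\subset V_0\oplus\dots\oplus V_g\,.
\end{equation}
Write
\[
G(t)x=(u(t,x),Y(t,x))\in V_0\oplus(V_1\oplus\dots\oplus V_n)\,.
\]
The map $Y(t,\cdot)$ has kernel $K_t$, so $\dim Y(t,A)=\dim\pi_t(A)$.

\subsection{Reduction to the broad case}
Logarithms are to base $2$. We write $H$ for Shannon entropy and $h$ for differential entropy. We often use that $H(Z\mid Z')\le\log C$ if $Z$ takes at most $C$ values once $Z'$ is known. Integer parts of vectors are taken coordinatewise, and $x_\lambda=2^{-\lambda}\fl{2^\lambda x}$ for vectors $x$ and integers $\lambda\ge0$. Let $\T_N=(2^{-N}\Z\cap[0,1))^p$.

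The following proposition, proved in Section \ref{sec broad}, says that affinely independent points in a typical fiber force the image to be large.

\begin{proposition}\label{prop broad}
Let $1\le d\le r$, $1\le N\le\bar N$ and $0<\theta\le1$. Let $T\in\T_{\bar N}$ and $X_0,\dots,X_d\in[0,1]^n$ be random variables with finitely many values, such that always
\begin{gather}
|Y(T,X_i)-Y(T,X_0)|_\infty\le2^{-N}\,,\qquad 1\le i\le d\,,\label{eq collide}\\
|(X_1-X_0)\wedge\dots\wedge(X_d-X_0)|\ge\theta\,.\label{eq transverse}
\end{gather}
Put $D=\sum_{i=0}^d(p\bar N-H(T\mid X_i))$. Then
\[
H(\fl{2^NY(T,X_0)}\mid T)\ge\beta_dN-C_0D-C\sqrt{N\log(2/\theta)}\,.
\]
\end{proposition}

We deduce from it a discretized form of the theorem.

\begin{proposition}\label{prop discrete}
Let $\mu$ be a probability measure on $[0,1)^n$ with $\mu(Q)\le C2^{-sk}$ for all dyadic cubes $Q$ of side $2^{-k}$. Let $0\le j<r$ and $0\le\alpha<\phi_j=\min(s-j,\beta_{j+1})$. Put $\eta=c_0(\phi_j-\alpha)$, with $c_0=c_0(n,p)>0$ sufficiently small. If $N$ is large, then for all sets $E_t\subset\Z^{n-r}$ with $\#E_t\le N2^{\alpha N}$,
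\[
2^{-pN}\sum_{t\in\T_N}\mu\{x:\fl{2^NY(t,x_N)}\in E_t\}\le2^{-\eta N}\,.
\]
\end{proposition}

\begin{proof}
Let $X=x_N$ with $x$ distributed according to $\mu$. Let $T$ be independent of $X$ and uniform in $\T_N$, and call the joint law $\PP_0$. Put $\bar Y=\fl{2^NY(T,X)}$ and $Z=(T,\bar Y)$. Suppose that $\PP_0(\bar Y\in E_T)>2^{-\eta N}$, and let $\PP_1$ be $\PP_0$ conditioned on this event.

Set $b=\fl{\sqrt N}$, $L=\fl{N/b}$ and $\vartheta=N^{-2}2^{-jb}$. For $0\le l\le L$ let $Q_l$ be the dyadic cube of side $2^{-lb}$ containing $X$. Consider the random variables
\[
\rho_l=\PP_1(Q_{l+1}\mid Q_l,Z)\,,\qquad 0\le l<L\,,
\]
where the conditional probability is evaluated at the values taken by $Q_{l+1}$, $Q_l$ and $Z$. Let $l^*$ be the first $l$ with $\rho_l<\vartheta$, and $l^*=L$ if there is none. Fix $l$ such that $\Omega=\{l^*=l\}$ has $\PP_1(\Omega)\ge1/(L+1)$, and put $\PP_2=\PP_1(\cdot\mid\Omega)$.

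On $\Omega$ we have $\PP_1(Q_l\mid Z)=\rho_0\cdots\rho_{l-1}\ge\vartheta^l$. So for each value of $Z$, at most $\vartheta^{-l}$ values of $Q_l$ occur on $\Omega$. Hence every law of $(X,T)$ supported in the support of $\PP_2$ satisfies
\begin{equation}\label{eq upper}
H(Q_l,\bar Y\mid T)\le\log(N2^{\alpha N}\vartheta^{-l})\le\alpha N+jlb+CN^{3/4}\,.
\end{equation}
Put $D'=\eta N+\log(4(L+1))$. Every law of $(X,T)$ that is bounded by $4\PP_2$ is bounded by $2^{D'}\PP_0$. By the assumption on $\mu$ and by Gibbs' inequality, respectively, it then satisfies
\begin{equation}\label{eq frostman}
H(Q_l\mid T)\ge slb-D'-C\,,\qquad H(T\mid X)\ge pN-D'\,.
\end{equation}
We claim that there is such a law with
\begin{equation}\label{eq lower}
H(\bar Y\mid Q_l,T)\ge\beta_{j+1}(N-lb)-C_0\eta N-CN^{3/4}\,.
\end{equation}
Adding \eqref{eq lower} to the first inequality in \eqref{eq frostman} and comparing with \eqref{eq upper} then gives
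\[
\alpha N\ge(s-j)lb+\beta_{j+1}(N-lb)-C_0\eta N-CN^{3/4}\ge(\phi_j-C_0\eta)N-CN^{3/4}\,.
\]
This is a contradiction for small $c_0$ and large $N$.

If $l=L$, then $N-lb<b$ and \eqref{eq lower} is trivial for $\PP_2$. So let $l<L$. Sample $(Q_l,Z)$ according to $\PP_2$, and then sample $X_0,\dots,X_{j+1}$ independently from the law of $X$ under $\PP_2(\cdot\mid Q_l,Z)$. With probability at least $1/2$ we have $\PP_1(\Omega\mid Q_l,Z)\ge\PP_1(\Omega)/2$. When this happens, every cube $Q$ satisfies
\[
\PP_2(Q_{l+1}=Q\mid Q_l,Z)\le2(L+1)\vartheta\,,
\]
because $\rho_l<\vartheta$ on $\Omega$. The $2^{-(l+1)b}$-neighborhood of an affine subspace of dimension at most $j$ meets at most $C2^{jb}$ dyadic subcubes of $Q_l$ of side $2^{-(l+1)b}$. So it has conditional probability at most $C(L+1)N^{-2}$. Consequently, with probability at least $1/4$, each $X_i$ with $i\ge1$ has distance at least $2^{-(l+1)b}$ from the affine span of $X_0,\dots,X_{i-1}$. We condition on this event. Then the law of each pair $(X_i,T)$ is bounded by $4\PP_2$.

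Now condition further on the value of $Q_l$, and let $z$ be its lower corner. The points $2^{lb}(X_i-z)$ satisfy the hypotheses of Proposition \ref{prop broad}, with $d=j+1$, $\theta=2^{-db}$, $\bar N=N$, and $N-lb$ in place of $N$. Each $X_i$ determines $Q_l$. So by \eqref{eq frostman}, the average of $D$ over the values of $Q_l$ is at most $(j+2)D'$. Given $(Q_l,T)$, the variables $\fl{2^NY(T,X_0-z)}$ and $\fl{2^NY(T,X_0)}$ determine each other up to $C$ values. Averaging the conclusion of Proposition \ref{prop broad} gives \eqref{eq lower} for the law of $(X_0,T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
It suffices to prove \eqref{eq exceptional}, and we may take $c_0\le1/n$. Choose $j$ with $\phi(\dim A)=\min(\dim A-j,\beta_{j+1})$. If $j=r$, the exceptional set is empty, since $\dim\pi_t(A)\ge\dim A-r$ for all $t$. Otherwise take $s<\dim A$ with $\alpha<\min(s-j,\beta_{j+1})$. After a dilation and a translation of $A$, Frostman's lemma \cite[Chapter 8]{Mat95} gives a measure $\mu$ as in Proposition \ref{prop discrete}, supported in $A$.

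Call $t\in\T_N$ bad if $\mu\{x:\fl{2^NY(t,x_N)}\in E_t\}\ge N^{-2}$ for some $E_t$ with $\#E_t\le N2^{\alpha N}$. By Proposition \ref{prop discrete}, for large $N$ there are at most $N^22^{(p-\eta)N}$ bad points.

Suppose that $t\in[0,1)^p$ and $\dim Y(t,A)<\alpha$. For any $N_0\ge2$ we can cover $Y(t,A)$ by dyadic cubes of sides $2^{-N}$, $N\ge N_0$, using at most $2^{\alpha N}$ cubes of side $2^{-N}$. For some $N\ge N_0$, the preimage of the cubes of side $2^{-N}$ has $\mu$-measure at least $N^{-2}$. Since $|Y(t,x)-Y(t_N,x_N)|\le C2^{-N}$, the point $t_N$ is bad if $N_0$ is large. Thus $t_N$ is bad for infinitely many $N$. The set of such $t$ has dimension at most $p-\eta$. Letting $s\to\dim A$ gives \eqref{eq exceptional}.
\end{proof}

\section{The broad case: Proof of Proposition \ref{prop broad}}\label{sec broad}

We will measure $Y$ at resolution $2^{-g\lambda}$ in degree $g$, and let $\lambda$ grow in steps. At each step a random walk shows that the new digits have full entropy along the submodule generated by the differences $X_i-X_0$.

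\subsection{Three lemmas}
For $0\le\lambda\le N$ let $S_\lambda$ be the map that multiplies $V_g$ by $2^{\min(g\lambda,N)}$. Let $\Pi_\gamma$ be the coordinate projection onto $V_0\oplus\dots\oplus V_\gamma$, and put
\[
P_\lambda(t,t')=S_\lambda G(t)G(t')^{-1}S_\lambda^{-1}\,.
\]
The first lemma says that at small scales every family looks flat.

\begin{lemma}\label{lem flat}
Let $t,t',t_*\in[0,1]^p$ with $|t-t'|_\infty\le2^{-\lambda}$. Then $\|P_\lambda(t,t')\|\le C$. If $\gamma\lambda\le N$, then
\[
\Pi_\gamma P_\lambda(t,t')=\Pi_\gamma\exp\big(2^\lambda(t'-t)\cdot B(t_*)\big)+O(2^{-\lambda}+|t-t_*|)\,.
\]
\end{lemma}

\begin{proof}
By \eqref{eq ode}, along the segment from $t'$ to $t$, parametrized by $[0,1]$, the matrix $P_\lambda(\cdot,t')$ solves a linear differential equation with coefficient
\[
(t'-t)\cdot S_\lambda(B-R)S_\lambda^{-1}\,.
\]
Since $R_a$ does not raise degrees, $\|S_\lambda R_aS_\lambda^{-1}\|\le C$. Moreover $S_\lambda B_aS_\lambda^{-1}=2^\lambda B_a\Lambda$, where $\Lambda$ multiplies each $V_g$ by a number in $(0,1]$. This number is $1$ for $g<\gamma$. So the coefficient is bounded, and equals
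\[
2^\lambda(t'-t)\cdot B(t_*)\Lambda+O(2^{-\lambda}+|t-t_*|)\,.
\]
Both claims follow from Gr\"onwall's inequality. For the second, note that the factor $\Lambda$ has no effect on the components of degree at most $\gamma$, because $B_a$ raises degrees by one.
\end{proof}

\begin{lemma}\label{lem minors}
Let $t_*\in[0,1]^p$, and let $w_1,\dots,w_d\in V_0$ satisfy $|w_i|\le C$ and $|w_1\wedge\dots\wedge w_d|\ge c\theta$. Then there are integers $d_1,\dots,d_n\ge0$ with $\sum_gd_g\ge\beta_d$ such that, for each $g$, the matrix with columns
\[
B(t_*)^\kappa w_i\in V_g\,,\qquad 1\le i\le d\,,\ |\kappa|=g\,,
\]
has a $d_g\times d_g$ minor of modulus at least $c\theta^n$. An empty minor counts as $1$.
\end{lemma}

\begin{proof}
Suppose first that the $w_i$ are orthonormal. By the definition of $\beta_d$ there are nonzero minors whose sizes add up to at least $\beta_d$. They stay bounded away from zero in a neighborhood of $(t_*,w_1,\dots,w_d)$. By compactness we get a uniform lower bound $c$. In general, an orthonormal basis of the span of the $w_i$ consists of combinations of the $w_i$ with coefficients at most $C/\theta$. The claim then follows from the Cauchy-Binet formula.
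\end{proof}

\begin{lemma}\label{lem poly}
Let $\psi:\R^a\to\R^{a'}$ be a polynomial map whose differential is surjective at some point. There is $C_\psi$ such that every random vector $\Theta\in[-1,1]^a$ with bounded density satisfies
\[
h(\psi(\Theta))\ge C_\psi\,(h(\Theta)-a-1)\,.
\]
\end{lemma}

\begin{proof}
Append $a-a'$ coordinate functions to $\psi$ to get a map $\tilde\psi:\R^a\to\R^a$ whose Jacobian $J$ is a nonzero polynomial. By B\'ezout's theorem, $\{J\ne0\}$ splits into finitely many Borel sets on which $\tilde\psi$ is injective. Conditioning on the set that contains $\Theta$ and changing variables gives
\[
h(\tilde\psi(\Theta))\ge h(\Theta)+\E\log|J(\Theta)|-C'\,,
\]
with $C'$ depending only on $\psi$. Choose $\varepsilon>0$ such that $I=\int_{[-1,1]^a}|J|^{-\varepsilon}$ is finite. By Gibbs' inequality, $h(\Theta)\le\varepsilon\,\E\log|J(\Theta)|+\log I$. Finally $h(\tilde\psi(\Theta))\le h(\psi(\Theta))+a-a'$. As $h(\Theta)\le a$, the claim follows.
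\end{proof}

We apply Lemma \ref{lem poly} to one particular map. Let $\nu$ be the number of multi-indices $\kappa$ in $p$ variables with $1\le|\kappa|\le n$. For $\xi^{i,q},\tilde\xi^{i,q}\in\R^p$, with $1\le i\le d$ and $1\le q\le\nu$, put
\begin{equation}\label{eq moments}
\psi_{i,\kappa}=\sum_{q=1}^\nu\big((\xi^{i,q})^\kappa-(\tilde\xi^{i,q})^\kappa\big)\,,\qquad 1\le i\le d\,,\ 1\le|\kappa|\le n\,.
\end{equation}
The vectors $(\partial_a\xi^\kappa)_\kappa$, for all $a$ and $\xi$, span $\R^\nu$, because a polynomial with zero gradient and zero constant term vanishes. Hence some $\nu$ of them span, and the differential of $\psi$ is surjective at some point.

\subsection{Freezing the directions}
We begin the proof of Proposition \ref{prop broad}. Put
\[
\ell=\Big\lceil\sqrt{N\log(2/\theta)}\,\Big\rceil\,,\qquad\zeta=2^{-n\ell}\,.
\]
The claim is trivial if $N\le C\ell$. So we may assume that $N$ is a large multiple of $\ell$, and then $2^{-N}$ is much smaller than $\theta$. Let $u_i=u(T,X_i)$. By \eqref{eq collide} and \eqref{eq transverse},
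\[
|(u_1-u_0)\wedge\dots\wedge(u_d-u_0)|\ge c\theta\,.
\]

The vector $(T,u_0,\dots,u_d)$, rounded to multiples of $\zeta$, takes at most $2^{C\ell}$ values. Conditioning on it does not increase the entropy that we want to bound from below. It increases $D$ by at most $C\ell$ on average. So it suffices to treat each conditional law. Fixing one outcome of that law as a representative, we get deterministic $t_*$ and $w_1,\dots,w_d\in V_0$ such that always
\begin{equation}\label{eq frozen}
|T-t_*|\le C\zeta\,,\qquad|u_i-u_0-w_i|\le C\zeta\,,\qquad|w_1\wedge\dots\wedge w_d|\ge c\theta\,.
\end{equation}
Write $B=B(t_*)$, and fix integers $d_g$ and minors as in Lemma \ref{lem minors}.

\subsection{Summing over scales}
Define
\[
Z_\lambda=\big(T_\lambda,\ \fl{S_\lambda Y(T_\lambda,X_0)}\big)\,,\qquad 0\le\lambda\le N\,.
\]
If $\lambda\le\lambda'$, then $Z_{\lambda'}$ determines $Z_\lambda$ up to $C$ values. Indeed, let $x,\tilde x$ be the values of $X_0$ in two outcomes with the same $Z_{\lambda'}$. Then $|S_\lambda G(T_{\lambda'})(x-\tilde x)|\le C$, where in degree $0$ we use that $x,\tilde x$ are bounded. By Lemma \ref{lem flat} the same holds with $T_\lambda$ in place of $T_{\lambda'}$.

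Let $\mathcal S$ be the set of multiples of $\ell$ in $[n\ell,N-n\ell]$. For $\lambda\in\mathcal S$ let $\gamma(\lambda)$ be the largest $g\le n$ with $g\lambda\le N-n\ell$, and put
\[
\Delta_\lambda=\sum_{i=0}^d\big(pn\ell-H(T_{\lambda+n\ell}\mid X_i,T_\lambda)\big)\,.
\]
By the chain rule, $D$ is the sum of the nonnegative numbers $p-H(T_{k+1}\mid X_i,T_k)$ over $0\le i\le d$ and $0\le k<\bar N$. The number $\Delta_\lambda$ is the part of this sum with $\lambda\le k<\lambda+n\ell$. Hence $\sum_{\lambda\in\mathcal S}\Delta_\lambda\le nD$.

\begin{lemma}\label{lem window}
For each $\lambda\in\mathcal S$,
\[
H(Z_{\lambda+\ell}\mid Z_\lambda)\ge\ell\Big(p+\sum_{g=1}^{\gamma(\lambda)}g\,d_g\Big)-C_0\Delta_\lambda-C\log(2/\theta)\,.
\]
\end{lemma}

We postpone the proof and finish the proposition. We have
\[
H(Z_{\lambda+\ell})\ge H(Z_\lambda)+H(Z_{\lambda+\ell}\mid Z_\lambda)-C\,.
\]
For each $1\le g\le n$ there are at least $N/(g\ell)-2n$ scales $\lambda\in\mathcal S$ with $\gamma(\lambda)\ge g$. Sum over $\mathcal S$ and use $(N/\ell)\log(2/\theta)\le\ell$. This gives
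\[
H(Z_N)\ge\Big(p+\sum_{g=1}^nd_g\Big)N-C_0D-C\ell\ge(p+\beta_d)N-C_0D-C\ell\,.
\]
Since $Z_N$ is a function of $(T_N,X_0)$,
\[
H(T\mid Z_N)\ge H(T\mid X_0,T_N)\ge p(\bar N-N)-D\,.
\]
The pair $(T,\fl{2^NY(T,X_0)})$ determines $(T,Z_N)$ up to $C$ values. So its entropy is at least $p\bar N+\beta_dN-C_0D-C\ell$. Subtracting $H(T)\le p\bar N$ proves Proposition \ref{prop broad}.

\subsection{Proof of Lemma \ref{lem window}}
Write $\gamma=\gamma(\lambda)$. Let $\omega=(T,X_0,\dots,X_d)$, with law $\PP$. An \emph{$i$-step} replaces the current outcome by a fresh sample from $\PP$, conditioned on the current values of $X_i$ and $T_\lambda$. Each step preserves the law $\PP$ and the value of $T_\lambda$.

Start from $\omega$. For each pair $(i,q)$ with $1\le i\le d$ and $1\le q\le\nu$, in a fixed order, perform a $0$-step and then an $i$-step. Let $\tau^{i,q}$ and $\tilde\tau^{i,q}$ be the values of $T$ after these two steps. Finish with one more $0$-step. Primes will refer to the final outcome, while unprimed variables refer to $\omega$.

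\subsubsection*{The displacement}
In the round $(i,q)$, the point $X_0$ changes only during the $i$-step, and $X_i$ is fixed during that step. So the change of $X_0$ is the value of $X_i-X_0$ before that step minus its value after that step. By \eqref{eq collide} and \eqref{eq frozen}, it equals
\[
G(\tau^{i,q})^{-1}(w_i+e)-G(\tilde\tau^{i,q})^{-1}(w_i+\tilde e)\,.
\]
Here $e$ and $\tilde e$ have size at most $C\zeta$ in degree $0$ and at most $C2^{-N}$ in all other degrees. Since $\gamma\lambda\le N-n\ell$, we get
\[
|S_\lambda e|\le C\,,\qquad|\Pi_\gamma S_\lambda e|\le C\zeta\,,
\]
and likewise for $\tilde e$. Also $S_\lambda w_i=w_i$ and $2^{-\lambda}\le\zeta$.

Let $t\in T_\lambda+[0,2^{-\lambda})^p$. Summing over the rounds and using Lemma \ref{lem flat}, we obtain
\begin{equation}\label{eq bounded}
|S_\lambda G(t)(X_0'-X_0)|\le C\,.
\end{equation}
By the same lemma, for $1\le g\le\gamma$ the component of $S_\lambda G(t)(X_0'-X_0)$ in $V_g$ is
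\begin{equation}\label{eq displacement}
\frac1{g!}\sum_{i,q}\Big[\big(2^\lambda(\tau^{i,q}-t)\cdot B\big)^g-\big(2^\lambda(\tilde\tau^{i,q}-t)\cdot B\big)^g\Big]w_i+O(\zeta)\,.
\end{equation}
Taking $t=T_\lambda$ in \eqref{eq bounded} shows that $\omega$ determines $Z_\lambda'$ up to $C$ values. Therefore
\begin{equation}\label{eq reduce}
H(Z_{\lambda+\ell}\mid Z_\lambda)=H(Z'_{\lambda+\ell}\mid Z'_\lambda)\ge H(Z'_{\lambda+\ell}\mid Z'_\lambda,\omega)\ge H(Z'_{\lambda+\ell}\mid\omega)-C\,.
\end{equation}
From now on we take $t=T'_{\lambda+\ell}$.

\subsubsection*{The times are nearly independent}
Consider the time produced by an $i$-step, where $0\le i\le d$, rounded to resolution $2^{-\lambda-n\ell}$. Its entropy given the entire past of the walk is
\[
H(T_{\lambda+n\ell}\mid X_i,T_\lambda)\ge pn\ell-\Delta_\lambda\,.
\]
In the same way, the entropy of $t$ given the entire past is at least $p\ell-\Delta_\lambda$. In particular,
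\begin{equation}\label{eq t}
p\ell-\Delta_\lambda\le H(t\mid\omega)\le p\ell\,.
\end{equation}
Let $\mathcal T$ be the list of the $2d\nu$ rounded times $\tau^{i,q}_{\lambda+n\ell}$ and $\tilde\tau^{i,q}_{\lambda+n\ell}$. By the chain rule and the upper bound in \eqref{eq t},
\[
H(\mathcal T\mid\omega,t)\ge2d\nu pn\ell-(2d\nu+1)\Delta_\lambda\,.
\]

Let $\xi^{i,q}$ be the sum of $2^\lambda(\tau^{i,q}_{\lambda+n\ell}-t)$ and a uniformly distributed point of $[0,\zeta)^p$. Define $\tilde\xi^{i,q}$ in the same way. The added points are independent of each other and of the walk. The vector $\Theta$ of all $\xi^{i,q}$ and $\tilde\xi^{i,q}$ has coordinates in $[-1,1]$, and
\[
h(\Theta\mid\omega,t)=H(\mathcal T\mid\omega,t)-2d\nu pn\ell\ge-C_0\Delta_\lambda\,.
\]
Apply Lemma \ref{lem poly} to each conditional law and average. The moments $\psi=\psi(\Theta)$ from \eqref{eq moments} then satisfy
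\begin{equation}\label{eq psi}
h(\psi\mid\omega,t)\ge-C_0\Delta_\lambda-C\,.
\end{equation}

\subsubsection*{The entropy of the endpoint}
The $B_a$ commute, and $\xi^{i,q}=2^\lambda(\tau^{i,q}-t)+O(\zeta)$, and similarly for $\tilde\xi^{i,q}$. So \eqref{eq displacement} equals $\Psi_g+O(\zeta)$, where
\[
\Psi_g=\sum_{i=1}^d\sum_{|\kappa|=g}\frac{\psi_{i,\kappa}}{\kappa!}B^\kappa w_i\,.
\]
For each $1\le g\le\gamma$, the minor from Lemma \ref{lem minors} selects $d_g$ coordinates of $\Psi_g$ and $d_g$ of the variables $\psi_{i,\kappa}$. Let $\Psi$ be the vector of all selected coordinates. Let $\psi^{(1)}$ consist of the selected variables and $\psi^{(2)}$ of the remaining ones. For fixed $\psi^{(2)}$, the map $\psi^{(1)}\mapsto\Psi$ is affine. Its linear part is block diagonal, with determinant of modulus at least $c\theta^{n^2}$. Since $\psi^{(2)}$ is bounded, \eqref{eq psi} gives
\begin{align*}
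h(\Psi\mid\omega,t)&\ge h(\psi^{(1)}\mid\psi^{(2)},\omega,t)-C\log(2/\theta)\\
&\ge-C_0\Delta_\lambda-C\log(2/\theta)\,.
\end{align*}
Let $\Xi$ be obtained from $\Psi$ by rounding the coordinates of degree $g$ to multiples of $2^{-g\ell}$. The cells of this grid have volume $2^{-\ell\sum_{g\le\gamma} g d_g}$, so
\begin{equation}\label{eq Xi}
H(\Xi\mid\omega,t)\ge\ell\sum_{g=1}^\gamma g\,d_g-C_0\Delta_\lambda-C\log(2/\theta)\,.
\end{equation}

For $g\le\gamma$ we have $g(\lambda+\ell)\le N$ and $2^{g\ell}\zeta\le1$. Hence the component of degree $g$ of
\[
S_{\lambda+\ell}Y(t,X_0')-S_{\lambda+\ell}Y(t,X_0)
\]
is $2^{g\ell}\Psi_g+O(1)$. It follows that $(\omega,Z'_{\lambda+\ell})$ determines $(t,\Xi)$ up to $C$ values, and so
\[
H(Z'_{\lambda+\ell}\mid\omega)\ge H(t\mid\omega)+H(\Xi\mid\omega,t)-C\,.
\]
Combining this with \eqref{eq reduce}, \eqref{eq t} and \eqref{eq Xi} proves Lemma \ref{lem window}. \qed

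\appendix
\section{List of indecomposable pencils}\label{sec list}

Kronecker's theorem \cite[Chapter XII]{Gant} states the following. After constant changes of bases in the domain and the target, every real pencil is a direct sum of blocks from Table \ref{table}, and these blocks are unique up to order. In the table, $X$ is the companion matrix of a power of an irreducible real polynomial, and $J_k$ is the nilpotent Jordan block of size $k$.

\begin{table}[h]
\centering
\begin{tabular}{c c c c}
block & spaces & $\pi_t$ & symbol for generic $t$\\
\hline\hline
$\mathbf L_k$, $k\ge0$ & $\R^{k+1}\to\R^k$ & $x\mapsto(x_i-tx_{i-1})_{i=1}^k$ & $\mathbf I_k$\\
$\mathbf L_k^*$, $k\ge0$ & $\R^{k}\to\R^{k+1}$ & transpose of $\mathbf L_k$ & $0$\\
$\mathbf R_X$ & $\R^k\to\R^k$ & $X-tI$ & $0$\\
$\mathbf R_{\infty,k}$ & $\R^k\to\R^k$ & $I-tJ_k$ & $0$\\
\hline
\end{tabular}
\medskip
\caption{Indecomposable representations of the Kronecker quiver}
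\label{table}
\end{table}

\begin{thebibliography}{99}

\bibitem{BDL} L. Becker, P. Durcik and F. Y.-H. Lin, \emph{On trilinear singular Brascamp-Lieb integrals}, arXiv preprint, 2024.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{Bru} P. Brunovsk\'y, \emph{A classification of linear controllable systems}, Kybernetika 6 (1970).

\bibitem{Christ} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Int. Math. Res. Not. (1998).

\bibitem{DZ} B. Doubrov and I. Zelenko, \emph{On geometry of curves of flags of constant type}, Cent. Eur. J. Math. 10 (2012).

\bibitem{FO} K. F\"assler and T. Orponen, \emph{On restricted families of projections in $\R^3$}, Proc. Lond. Math. Soc. 109 (2014).

\bibitem{Gan} S. Gan, \emph{Hausdorff dimension of unions of $k$-planes}, arXiv preprint, 2023.

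\bibitem{six} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague and H. Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv preprint, 2022.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. 12 (2024).

\bibitem{Gant} F. R. Gantmacher, \emph{The theory of matrices}, Vol. 2, Chelsea, 1959.

\bibitem{Guth} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015).

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{JJK} E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and T. Keleti, \emph{Hausdorff dimension and non-degenerate families of projections}, J. Geom. Anal. 24 (2014).

\bibitem{KOV} A. K\"aenm\"aki, T. Orponen and L. Venieri, \emph{A Marstrand-type restricted projection theorem in $\R^3$}, arXiv preprint, 2017.

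\bibitem{KWZ} N. H. Katz, S. Wu and J. Zahl, \emph{Kakeya sets from lines in $SL_2$}, Ars Inven. Anal. (2023).

\bibitem{Mar} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. 4 (1954).

\bibitem{Mat75} P. Mattila, \emph{Hausdorff dimension, orthogonal projections and intersections with planes}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975).

\bibitem{Mat95} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Ob} D. M. Oberlin, \emph{Exceptional sets of projections, unions of $k$-planes and associated transforms}, Israel J. Math. 202 (2014).

\bibitem{PYZ} M. Pramanik, T. Yang and J. Zahl, \emph{A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\R^3$}, arXiv preprint, 2022.

\bibitem{TW} T. Tao and J. Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. 16 (2003).

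\bibitem{Zahl} J. Zahl, \emph{Unions of lines in $\R^n$}, Mathematika 69 (2023).

\end{thebibliography}

\end{document}
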